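\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\title[Genus one curves: cyclic algebras and admissible indices]{Genus one curves on Severi--Brauer varieties: cyclic algebras and admissible indices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Br}{\mathrm{Br}}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
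\newcommand{\End}{\mathcal{E}nd}
\newcommand{\dv}{\mathrm{div}}

\begin{document}

\begin{abstract}
We study the question: for which integers $n$ is every Severi--Brauer variety of index $n$ split by a curve of genus one?

First, we show that the Severi--Brauer variety of a cyclic algebra of degree $n\geq 3$ contains an elliptic normal curve as soon as the base field contains $\zeta_n+\zeta_n^{-1}$ and has characteristic prime to $2n$. Over an infinite field, these curves form a unirational family. This applies to every algebra of degree $6$ in characteristic other than $2$ and $3$.

Second, we show that the answer is negative for every $n\neq 4$ that is not squarefree. For fields containing the real cyclotomic numbers, this settles the question for all $n$ except the squarefree integers with a prime factor at least $7$. A counterexample for one of those would produce a noncyclic division algebra of prime degree.
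\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Is every Brauer class split by a curve of genus one? This question of Clark and Saltman has a positive answer for classes of index at most $5$, by de Jong and Ho \cite{dJH}. It also has a positive answer for all classes over a number field, by Antieau, Auel and Scavia \cite{AAS}. In general the answer is negative: Reichstein and Scavia \cite{RS} found counterexamples over iterated Laurent series fields, whose index is a sufficiently high power of a prime. Two problems are left by these results. One is to decide for which indices the answer is positive. The other, discussed in \cite{AAS}, is to decide whether it is positive for all cyclic algebras.

Over a general field $k$ there are two known approaches to cyclic algebras. If $k$ is large, one can smooth a polygon of lines \cite{AAS}. If there is an elliptic curve over $k$ with full level-$n$ structure, then its torsors split all cyclic algebras of degree $n$; see Antieau--Auel \cite{AA} and Mackall--Rekuski \cite{MR}. The first approach says nothing about finitely generated fields. The second needs a noncuspidal rational point on a modular curve whose genus grows with $n$. Our first result needs neither hypothesis.

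\begin{thmx}[Theorem \ref{thm:cyclic}]\label{thmA}
Let $n\geq 3$. Let $k$ be an infinite field of characteristic not dividing $2n$, and assume $\zeta_n+\zeta_n^{-1}\in k$. Let $A$ be a cyclic $k$-algebra of degree $n$.

Then $\SB(A)$ contains an elliptic normal curve. In fact, the Hilbert scheme of elliptic normal curves in $\SB(A)$ is unirational over $k$.
\end{thmx}

Unirationality was known for $n\leq 5$; see \cite{dJH} and the introduction to \cite{AAS}. For $n=6$ the hypothesis on $\zeta_n$ is automatic and every algebra is cyclic. That classes of index $6$ are split by genus one curves is reported in \cite{AAS} as unpublished work of Auel.

We do not construct the curve directly. Instead we realize $A$ as a fiber of an Azumaya algebra on an elliptic curve that depends on $A$, and we take a moduli space of modules over this Azumaya algebra. The passage from a Brauer class on an elliptic curve to the classes split by one of its torsors goes back to Lichtenbaum \cite{Li}; see also \cite{CK}. The version we use is an instance of the twisted Fourier--Mukai transform \cite{Ca,KL}. The elliptic curve is a member of a pencil on which a symbol has no residues, as for the tempered polynomials of Rodriguez Villegas \cite{RV}.

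In the other direction, we determine what genus one curves split over the fields used by Reichstein and Scavia.

\begin{thmx}[Theorem \ref{thm:laurent}]\label{thmB}
Let $k$ be algebraically closed of characteristic zero and let $F=k((t_1))\cdots((t_m))$. A class in $\Br(F)$ is split by a genus one curve if and only if it has a cyclic splitting field or has index $4$.
\end{thmx}

Call $n$ \textit{admissible over $k$} if, for every field extension $F/k$, every class of index $n$ in $\Br(F)$ is split by a genus one curve over $F$. Belmans and Van den Bergh recently proved that algebras of degree $5$ are cyclic \cite{BVdB}. Together with the two theorems above, this gives:

\begin{thmx}[Theorem \ref{thm:indices}]\label{thmC}
Let $k$ be a field of characteristic zero with $\zeta_n+\zeta_n^{-1}\in k$.
\begin{enumerate}
\item If $n$ is not squarefree, then $n$ is admissible over $k$ if and only if $n=4$.
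\item If $n$ divides $30$, then $n$ is admissible over $k$.
\item If $n$ is squarefree and not admissible over $k$, then there is a noncyclic division algebra of prime degree $p\mid n$ over some extension of $k$.
\end{enumerate}
\end{thmx}

Thus, among the integers with no prime factor above $5$, the admissible ones are exactly
\[1,\ 2,\ 3,\ 4,\ 5,\ 6,\ 10,\ 15,\ 30.\]
Note that $12$ is missing although $3$ and $4$ are present. So the question cannot be studied one prime at a time (Example \ref{exmp:twelve}).

We do not completely solve either of the two problems above. We do not treat cyclic algebras when $\zeta_n+\zeta_n^{-1}\notin k$, and we do not decide whether any prime $p\geq 7$ is admissible.

\subsection*{Outline}
Section \ref{sec:azumaya} shows how an Azumaya algebra on an elliptic curve produces elliptic normal curves in the Severi--Brauer varieties of its fibers. Section \ref{sec:cyclic} constructs such an algebra with a prescribed cyclic fiber and proves Theorem \ref{thmA}. Section \ref{sec:laurent} proves Theorems \ref{thmB} and \ref{thmC}.

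\subsection*{Notation and Conventions}
\begin{itemize}
\item For a field $k$, we write $k^s\subset\overline{k}$ for a separable and an algebraic closure, $G_k=\mathrm{Gal}(k^s/k)$, and $\zeta_n\in k^s$ for a primitive $n$th root of unity.
\item A genus one curve is smooth, projective and geometrically connected. It \textit{splits} $\alpha\in\Br(k)$ if $\alpha$ vanishes over its function field. In that case $\alpha$ vanishes over every field where the curve has a point.
\item An \textit{elliptic normal curve} in a Severi--Brauer variety of dimension $n-1$ is a genus one curve which is embedded, over $\overline{k}$, by a complete linear system of degree $n$.
\item Let $\chi\in\HH^1(k,\mathbb{Z}/n\mathbb{Z})$ correspond to the Galois algebra $L$ with generator $\sigma$, and let $b\in k^\times$. The cyclic algebra $(\chi,b)$ is generated by $L$ and $z$, with $z^n=b$ and $zf=\sigma(f)z$ for $f\in L$. We use the same notation for its Brauer class, which is bilinear in $\chi$ and $b$. Our reference for cyclic algebras and residues is \cite{GS}.
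\end{itemize}

\section{Azumaya algebras on elliptic curves}\label{sec:azumaya}
In this section $E$ is an elliptic curve over a field $k$, with origin $O$, and $n\geq 3$ is invertible in $k$. Let $\cA$ be an Azumaya algebra of degree $n$ on $E$. By Tsen's theorem $\Br(E_{k^s})$ has no $n$-torsion, so $\cA_{k^s}\cong\End(V)$ for a vector bundle $V$ of rank $n$. The bundle $V$ is unique up to tensoring with a line bundle. Hence
\[c(\cA):=\deg(V)\bmod n\]
is well defined. For $P\in E(k)$ we write $\cA_P$ for the fiber of $\cA$ at $P$, a central simple $k$-algebra of degree $n$.

\begin{proposition}\label{prop:fm}
Suppose that $c(\cA)=1$. Then there is an $E$-torsor $C$ which embeds in $\SB(\cA_P)$ as an elliptic normal curve for every $P\in E(k)$.
\end{proposition}

\begin{proof}
Choose $V$ of degree $1$, and put $J=\mathbf{Pic}^0_E\cong E$. By Morita equivalence, every $\cA_{k^s}$-module that is a vector bundle of rank $n$ and degree $1$ is isomorphic to $V\otimes L$ for a unique $L\in J(k^s)$. In particular ${}^gV\cong V\otimes L_g$ as modules for each $g\in G_k$, and $g\mapsto L_g$ is a continuous cocycle. Let $C$ be the corresponding $J$-torsor. Thus $C_{k^s}=J_{k^s}$, and $g$ acts on $C(k^s)$ by $L\mapsto L_g\otimes{}^gL$.

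We first construct a universal module on $C\times E$. Let $p:C\times E\to C$ be the projection. For a vector bundle $\mathcal{W}$ on $(C\times E)_{k^s}$, write $\lambda(\mathcal{W})=\det Rp_*\mathcal{W}$. Let $\cP$ be the Poincar\'e bundle, trivial along $J\times\{O\}$, and put $\cV_0=V\otimes\cP$. The restriction of $\cV_0$ to a fiber of $p$ has Euler characteristic $1$. Hence
\[\lambda(\cV_0\otimes p^*N)\cong\lambda(\cV_0)\otimes N\]
for every line bundle $N$ on $C_{k^s}$. So, up to isomorphism, $\cV=\cV_0\otimes p^*\lambda(\cV_0)^{-1}$ is the only such twist on which $\lambda$ is trivial. Fix a trivialization of $\lambda(\cV)$.

For $g\in G_k$, the $\cA$-modules ${}^g\cV$ and $\cV$ differ by a line bundle on $(C\times E)_{k^s}$. By the definition of $C$, this line bundle is trivial on the fibers of $p$ over $C(k^s)$. By the seesaw theorem it is pulled back from $C_{k^s}$. It is then trivial, because $\lambda({}^g\cV)$ is trivial. The module automorphisms of $\cV$ are the scalars, and they act on $\lambda(\cV)$ with weight one. So there is exactly one isomorphism ${}^g\cV\cong\cV$ that respects the trivializations. By uniqueness these isomorphisms form a descent datum, and $\cV$ descends to an $\cA$-module on $C\times E$.

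Next we compute a degree, which we may do over $\overline{k}$. In $K_0(E_{\overline{k}})$, the class of $V$ is $n[\OO_E]$ plus a combination of classes of points. The bundle $\lambda(\cP)$ has degree $-1$, because $Rp_*\cP$ is a skyscraper sheaf of length one placed in cohomological degree $1$. The bundle $\cP$ has degree $0$ on every curve $J\times\{e\}$. Therefore $\deg\lambda(\cV_0)=-n$.

Now let $P\in E(k)$ and $A=\cA_P$. Let $\cV_P$ be the restriction of $\cV$ to $C\times\{P\}$. Over $k^s$ we have $\cV_P\cong V_P\otimes\ell$, where $\ell$ is a line bundle of degree $n$. The left $A$-module $\HH^0(C,\cV_P)$ has dimension $n^2$, so it is free of rank one. A generator gives a map $A\otimes\OO_C\to\cV_P$. Over $k^s$ we have $A=V_P\otimes V_P^\vee$, and this map is the tensor product of $\mathrm{id}_{V_P}$ with the evaluation map
\[V_P^\vee\otimes\OO_C\cong\HH^0(C_{k^s},\ell)\otimes\OO_C\longrightarrow\ell.\]
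Its kernel is therefore a family of left ideals of codimension $n$ in $A$. Such a family is a $k$-morphism $C\to\SB(A)$. Over $k^s$ this morphism is the embedding given by the complete linear system of $\ell$.
\end{proof}

The invariant $c(\cA)$ can be adjusted by an elementary transformation at a point where the fiber has small index.

\begin{lemma}\label{lem:hecke}
Let $m$ be a multiple of the index of $\cA_O$, with $0\leq m<n$. Then there is an Azumaya algebra $\cA'$ on $E$, isomorphic to $\cA$ away from $O$, with $c(\cA')=c(\cA)+m$.
\end{lemma}

\begin{proof}
The algebra $\cA_O$ has a right ideal $I$ of dimension $mn$. Let $\mathcal{I}\subset\cA$ be its preimage, and put $\cA'=\End_{\cA}(\mathcal{I})$. Over $k^s$ we have $I=\mathrm{Hom}(V_O,W)$ for a subspace $W\subset V_O$ of dimension $m$. Then $\mathcal{I}=\mathcal{H}om(V,V')$ with $V'=\ker(V\to V_O/W)$. Hence $\cA'_{k^s}=\End(V')$, and $\deg V'=\deg V-(n-m)$.
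\end{proof}

\section{Cyclic algebras}\label{sec:cyclic}
Throughout this section $n\geq 3$, and $k$ is an infinite field of characteristic not dividing $2n$. We write $\zeta=\zeta_n$ and assume $\zeta+\zeta^{-1}\in k$. We put
\[\delta=\zeta-\zeta^{-1},\qquad d=\delta^2\in k^\times,\]
so that $k(\delta)=k(\zeta)$. We allow $\delta\in k$.

\subsection{Characters and the norm one torus}
Let $T$ be the $k$-torus $u^2-dw^2=1$. The coordinate $x=u+\delta w$ identifies $T$ with $\mathbb{G}_m$ over $k(\delta)$, and we name points of $T$ by this coordinate. The point $x=\zeta$ is $k$-rational, since it has $(u,w)=\big((\zeta+\zeta^{-1})/2,\,1/2\big)$. Hence $T[n]\cong\mathbb{Z}/n\mathbb{Z}$, and for each field $F/k$ the $n$th power map gives an exact sequence
\begin{equation}\label{eq:kummer}
T(F)\xrightarrow{\ n\ }T(F)\xrightarrow{\ \partial\ }\HH^1(F,\mathbb{Z}/n\mathbb{Z})\longrightarrow\HH^1(F,T).
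\end{equation}
This form of Kummer theory is well known; see for example \cite{Ko}. If $\delta\in F$, then $(\partial x,y)$ is the usual symbol algebra $(x,y)_n$.

\begin{lemma}\label{lem:character}
Every $\chi\in\HH^1(k,\mathbb{Z}/n\mathbb{Z})$ can be written as
\[\chi=\partial a+\psi,\qquad a=\frac{\tau_0+\delta}{\tau_0-\delta},\]
where $2\psi=0$, and where $\tau_0\in k$ satisfies $\tau_0^2\neq d$.
\end{lemma}

\begin{proof}
The torus $T$ splits over an extension of degree at most $2$, so $\HH^1(k,T)$ is killed by $2$. If $n$ is odd, it follows that $\chi$ maps to zero in $\HH^1(k,T)$, and we take $\psi=0$. If $n$ is even, it follows that $\HH^1(k,T[2])\to\HH^1(k,T)$ is surjective. We then take $\psi$ to be a class coming from $T[2]\subset T[n]$ with the same image as $\chi$.

In both cases $\chi-\psi=\partial a$ for some $a\in T(k)$, by (\ref{eq:kummer}). The map $\tau\mapsto(\tau+\delta)/(\tau-\delta)$ is a $k$-isomorphism from $\{\tau^2\neq d\}\subset\mathbb{A}^1$ onto $T\smallsetminus\{1\}$. In particular $T(k)$ is infinite, so we may multiply $a$ by an $n$th power to ensure $a\neq 1$.
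\end{proof}

\subsection{A pencil of elliptic curves}
For $r\in k\smallsetminus\{0,\pm1\}$, let $E=E_r$ be the smooth projective model of the curve
\begin{equation}\label{eq:curve}
\tau^2(v^2-1)=d\,(v^2-r^2).
\end{equation}
It is a double cover of the $v$-line branched at $v=\pm1,\pm r$, so it has genus one. Let $O$ and $O'$ be the rational points over $v=1$ and $v=r$. We take $O$ as the origin. Over $v=\infty$ there are two geometric points $\infty_+$ and $\infty_-$, where $\tau=\delta$ and $\tau=-\delta$ respectively. Define
\[x=\frac{\tau+\delta}{\tau-\delta}\in T(k(E)),\qquad y=\frac{4(v-1)(v-r)}{1-r^2}\in k(E)^\times.\]
Equation (\ref{eq:curve}) is equivalent to $\tau^2-d=d(1-r^2)/(v^2-1)$. Hence
\begin{equation}\label{eq:x}
x^{\pm1}=\frac{(\tau\pm\delta)^2(v^2-1)}{d\,(1-r^2)}.
\end{equation}
From these formulas we read off the following properties.
\begin{enumerate}[label=(E\arabic*)]
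\item\label{E1} We have $\dv(x)=2\infty_--2\infty_+$. So $x$ is a morphism $E\smallsetminus\{\infty_\pm\}\to T$. Its values at $O$ and $O'$ are $1$ and $-1$.
\item\label{E2} We have $\dv(y)=2H$, where $H=O+O'-\infty_+-\infty_-$.
\item\label{E3} The function $x/y$ has value $1$ at $\infty_+$, and $xy$ has value $1$ at $\infty_-$.
\item\label{E4} None of $x$, $y$, $xy$ is a square in $\overline{k}(E)$.
\end{enumerate}
To see \ref{E4}, note that modulo squares these functions are $v^2-1$, $(v-1)(v-r)$ and $(v+1)(v-r)$. The field $\overline{k}(E)$ is obtained from $\overline{k}(v)$ by adjoining a square root of $(v^2-1)(v^2-r^2)$, so none of them becomes a square.

The next lemma lets us prescribe the values of $x$ and $y$ at a rational point.

\begin{lemma}\label{lem:point}
Let $\tau_0\in k$ with $\tau_0^2\neq d$, and let $b\in k^\times$. Put $s=4d/(\tau_0^2-d)$ and $q=(s-b)^2+4s$. Assume that
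\begin{equation}\label{eq:generic}
q\,(q-8b)(s-b)(s-b+4)\neq0.
\end{equation}
Then $r=1-8b/q$ is not $0$ or $\pm1$. Moreover there is a point $P\in E_r(k)$, different from $O$, $O'$ and $\infty_\pm$, with $\tau(P)=\tau_0$ and $y(P)=b$.
\end{lemma}

\begin{proof}
Put $v_0=(s^2-b^2+4s)/q$. Direct computation gives
\[v_0-1=\frac{2b(s-b)}{q},\qquad v_0+1=\frac{2s(s-b+4)}{q},\qquad v_0-r=\frac{2b(s-b+4)}{q},\]
\[1-r^2=\frac{16\,b(s-b)(s-b+4)}{q^2}.\]
By (\ref{eq:generic}) these four quantities are nonzero, and so is $r$. They show that $4(v_0^2-1)/(1-r^2)=s$, which says that $P=(v_0,\tau_0)$ satisfies (\ref{eq:curve}). They also show that $4(v_0-1)(v_0-r)/(1-r^2)=b$.
\end{proof}

\subsection{The Azumaya algebra}
Fix $E=E_r$ and $\psi\in\HH^1(k,\mathbb{Z}/n\mathbb{Z})$ with $2\psi=0$. Consider the character $\chi_E=\partial x+\psi$ over $k(E)$, and the cyclic $k(E)$-algebra
\[B=(\chi_E,\,y).\]

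\begin{lemma}\label{lem:unramified}
The class of $B$ lies in $\Br(E)$. Its value at $O$ has index at most $2$, and is trivial if $n$ is odd.
\end{lemma}

\begin{proof}
We check that all residues vanish. The class $(\psi,y)$ is unramified, since $2\psi=0$ and $y$ has even valuation everywhere. It remains to consider $(\partial x,y)$.

Away from $\infty_\pm$ the character $\partial x$ is unramified, by \ref{E1}. So the residue at a closed point $Q$ there is $\pm\,\mathrm{ord}_Q(y)\,\partial(x(Q))$. This is zero unless $Q$ is $O$ or $O'$. At those two points it is $\pm\partial(x(Q)^2)=0$.

The completion of $k(E)$ at a closed point over $v=\infty$ contains $\delta$. In that field, \ref{E3} and Hensel's lemma show that $x$ is $y^{\pm1}$ times an $n$th power. Our class becomes $\pm(y,y)_n=(y,-1)_n$. Its residue is trivial because $y$ has even valuation.

Finally, $x(O)=1$, so $\partial x$ vanishes over the completion at $O$. Over this completion $B$ is therefore split by the constant extension $k_\psi$ cut out by $\psi$. Hence the value at $O$ is split by $k_\psi$. This field has degree at most $2$, and equals $k$ if $n$ is odd.
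\end{proof}

Since the class of $B$ is unramified, every maximal $\OO_E$-order in $B$ is an Azumaya algebra \cite{AG}. When $n$ is even, Lemma \ref{lem:hecke} may be unable to change the parity of $c(\cA)$. So we need to compute this parity.

\begin{proposition}\label{prop:parity}
If $n$ is even, then $B$ contains a maximal $\OO_E$-order $\cA$ with $c(\cA)$ odd.
\end{proposition}

\begin{proof}
Let $\pi:Y\to E$ be the cyclic cover of smooth curves defined by $\chi_E$, with generator $\sigma$. We let $\sigma$ act on divisors so that $\dv(\sigma f)=\sigma\,\dv(f)$. Over $\overline{k}$ the cover is obtained by adjoining $x^{1/n}$. By \ref{E1} and \ref{E4}, it is geometrically connected and \'etale away from $\infty_\pm$. Over each of $\infty_\pm$ it has two geometric points, with inertia group $\langle\sigma^2\rangle$. By the Riemann--Hurwitz formula, $\OO_Y$ has Euler characteristic $2-n$.

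Let $R$ be the sum of the four geometric points over $\infty_\pm$. Choose geometric points $o$ and $o'$ of $Y$ over $O$ and $O'$, and put
\[D=o+\sigma^{n/2}o+o'+\sigma^{n/2}o'-R.\]
The group $G_k$ acts on the fibers over $O$ and $O'$ through the characters $\psi$ and $\partial(-1)+\psi$. Both are killed by $2$, so $D$ is defined over $k$. The divisor $D$ has degree zero, and $\pi_*D=\dv(y)$. Put $D_i=D+\sigma D+\dots+\sigma^{i-1}D$. Then $D_n=\pi^*\pi_*D$ is the divisor of $y$ on $Y$.

Write $B=\bigoplus_{i=0}^{n-1}k(Y)z^i$ with $z^n=y$. The subsheaves $\Lambda_i=\pi_*\OO_Y(D_i)\,z^i$ of $B$ satisfy $\Lambda_i\Lambda_j=\Lambda_{i+j}$ and $\Lambda_n=\Lambda_0$. Hence $\Lambda=\bigoplus_{i=0}^{n-1}\Lambda_i$ is an $\OO_E$-order. Let $\cA$ be a maximal order containing it.

For the rest of the proof we work over $\overline{k}$. Write $\cA=\End(V)$. Then $V$ is a torsion-free module over $\Lambda_0=\pi_*\OO_Y$, and it has rank $n$ over $\OO_E$. So $V=\pi_*\OO_Y(M)$ for a divisor $M$ on $Y$. Comparing Euler characteristics gives
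\[\deg V=\deg M+2-n.\]
It remains to show that $\deg M$ is odd.

The element $z$ acts on the generic fiber $\overline{k}(Y)$ of $V$ by $f\mapsto h\,\sigma(f)$, for some $h\in\overline{k}(Y)^\times$. The inclusion $\Lambda_1V\subset V$ then reads $\OO_Y(D+\sigma M-\dv(h))\subset\OO_Y(M)$. These two line bundles have the same degree, so they are equal. Thus
\begin{equation}\label{eq:MD}
M-\sigma M\sim D.
\end{equation}

Factor $\pi$ as $Y\xrightarrow{\rho}Y_2\xrightarrow{\varphi}E$, where $Y_2=Y/\langle\sigma^2\rangle$. The map $\varphi$ is the \'etale double cover given by $\sqrt{x}$. So $Y_2$ has genus one, and $\sigma$ acts on it as translation by a point of order $2$. The class $\varepsilon=[e-\sigma e]\in\Pic^0(Y_2)$ is therefore independent of $e\in Y_2$, and $2\varepsilon=0$. Pushing (\ref{eq:MD}) forward along $\rho$ gives
\[(\deg M)\,\varepsilon=[\rho_*D].\]

We compute the right side. First, $\rho_*R=\varphi^*(\infty_++\infty_-)$. Next, the class of $\rho_*(o+\sigma^{n/2}o)$ is $[\varphi^*O]$ if $n/2$ is odd, and is $[\varphi^*O]+\varepsilon$ if $n/2$ is even. The same holds for $o'$ and $O'$. Since $2\varepsilon=0$, we get $[\rho_*D]=[\varphi^*H]$ in both cases.

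If $\varphi^*H$ were principal, then $y$ would be a square in $\overline{k}(E)(\sqrt{x})$, by \ref{E2}. Then $y$ or $xy$ would be a square in $\overline{k}(E)$, contrary to \ref{E4}. Hence $(\deg M)\,\varepsilon\neq0$, and $\deg M$ is odd.
\end{proof}

\subsection{Elliptic normal curves}
For a central simple $k$-algebra $A$ of degree $n$, let $\mathrm{Ell}(A)$ be the open subscheme of the Hilbert scheme of $\SB(A)$ that parametrizes elliptic normal curves. It is a geometrically integral $k$-variety \cite[Section 2]{AAS}.

\begin{theorem}\label{thm:cyclic}
Let $A$ be a cyclic $k$-algebra of degree $n$. Then $\SB(A)$ contains an elliptic normal curve, and $\mathrm{Ell}(A)$ is unirational over $k$.
\end{theorem}

\begin{proof}
Write $A=(\chi,b)$, and choose $\tau_0$ and $\psi$ as in Lemma \ref{lem:character}. For fixed $\tau_0$, condition (\ref{eq:generic}) excludes only finitely many values of $b$. So we can arrange it by multiplying $b$ by an $n$th power. Let $E=E_r$ and $P$ be as in Lemma \ref{lem:point}, and form the algebra $B$. Near $P$ the character $\chi_E$ is unramified and $y$ is a unit. Their values at $P$ are $\chi$ and $b$. So every Azumaya order in $B$ has fiber $A$ at $P$.

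If $n$ is odd, let $\cA$ be any maximal order in $B$. Then $\cA_O$ is split, by Lemma \ref{lem:unramified}. If $n$ is even, let $\cA$ be the order of Proposition \ref{prop:parity}. Then $\cA_O$ has index at most $2$, and $1-c(\cA)$ is even. In both cases Lemma \ref{lem:hecke} gives an Azumaya algebra $\cA'$ with $c(\cA')=1$ and $\cA'_P\cong A$. By Proposition \ref{prop:fm}, $\SB(A)$ contains an elliptic normal curve with Jacobian $E_r$.

Now repeat the construction over $k(t)$, with $bt^n$ in place of $b$. Condition (\ref{eq:generic}) holds, and the resulting $r\in k(t)$ is not constant. The branch points $1,-1,r,-r$ have cross-ratio $\big((1-r)/(1+r)\big)^2$, so $j(E_r)$ is not constant either. We obtain a rational map $\mathbb{A}^1\dashrightarrow\mathrm{Ell}(A)$ along which the $j$-invariant varies. Over $\overline{k}$, two elliptic normal curves of degree $n$ with the same $j$-invariant are projectively equivalent. Hence the induced map
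\[\mathbf{PGL}_1(A)\times\mathbb{A}^1\dashrightarrow\mathrm{Ell}(A)\]
is dominant. Its source is rational over $k$.
\end{proof}

Over a finite field $A$ is split, so $\SB(A)$ contains an elliptic normal curve in that case too.

\begin{corollary}\label{cor:six}
Suppose that $n\in\{6,10,15,30\}$. Then the conclusions of Theorem \ref{thm:cyclic} hold for every central simple $k$-algebra of degree $n$. For $n=6$, they hold over every infinite field of characteristic other than $2$ and $3$.
\end{corollary}

\begin{proof}
Algebras of degree $2$ are cyclic. So are algebras of degree $3$, by Wedderburn's theorem, and of degree $5$, by \cite[Theorem A]{BVdB}. A tensor product of cyclic algebras of coprime degrees is cyclic. By primary decomposition, every algebra of degree dividing $30$ is therefore cyclic. For the last claim, note that $\zeta_6+\zeta_6^{-1}=1$.
\end{proof}

\section{Indices that are not squarefree}\label{sec:laurent}
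In this section $k$ is algebraically closed of characteristic zero, except in Theorem \ref{thm:indices}, and $F=k((t_1))\cdots((t_m))$. The field $F$ has a henselian valuation with residue field $k$, and $G_F\cong\widehat{\mathbb{Z}}^m$ is abelian. The idea of testing the Clark--Saltman question over $F$, through the Galois action on torsion points, is due to Reichstein and Scavia \cite{RS}.

\subsection{Torsors over iterated Laurent series fields}
For an elliptic curve $E/F$, we write $E_{\mathrm{tors}}$ for the torsion subgroup of $E(\overline{F})$.

\begin{lemma}\label{lem:dichotomy}
Every elliptic curve $E/F$ satisfies one of the following:
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} $E(F)$ has a point of every finite order;
\item\label{T2} for some $g\in G_F$, the endomorphism $g-1$ of $E_{\mathrm{tors}}$ is surjective, with kernel of order at most $4$.
\end{enumerate}
\end{lemma}

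\begin{proof}
We claim that the action of $G_F$ on $E_{\mathrm{tors}}$ has one of two forms.
\begin{enumerate}[label=(\alph*)]
\item The group $E_{\mathrm{tors}}$ is identified with the torsion of an elliptic curve over $k$, and $G_F$ acts through automorphisms of that curve.
\item There is a stable subgroup of $E_{\mathrm{tors}}$ isomorphic to $\mathbb{Q}/\mathbb{Z}$, and $G_F$ acts on it and on the quotient $\mathbb{Q}/\mathbb{Z}$ by the same character $G_F\to\{\pm1\}$.
\end{enumerate}
Both forms are preserved by quadratic twisting.

If $j=j(E)$ lies in $k$, then $E$ is a twist of a constant curve and (a) holds. Otherwise $E$ is a quadratic twist of a curve $E_0$ defined over $k(j)$. The valuation of $F$ has residue field $k$, so it restricts to a place of $k(j)/k$. Then $F$ contains the henselization $F_0$ of $k(j)$ at that place, and $F_0$ has the same absolute Galois group as its completion. If $E_0$ has potentially good reduction at this place, then (a) holds by \cite[Theorem 2]{ST}. If not, then $E_0$ becomes a quadratic twist of a Tate curve over the completion \cite[Chapter V, \S5]{Si}, and (b) holds. This proves the claim.

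In case (a), if the action is trivial then \ref{T1} holds. Otherwise some $g$ acts as an automorphism $u\neq1$. Then $u-1$ is an isogeny of degree at most $4$, which gives \ref{T2}. In case (b), if the character is trivial then \ref{T1} holds. Otherwise some $g-1$ acts as $-2$ on both the subgroup and the quotient, which gives \ref{T2}.
\end{proof}

For constant $E$, the next lemma is part of \cite[Theorem B]{MR}.

\begin{lemma}\label{lem:T1}
If $E$ satisfies \ref{T1}, then every class $\alpha\in\Br(F)$ that is split by an $E$-torsor $C$ has a cyclic splitting field.
\end{lemma}

\begin{proof}
There is an exact sequence, compatible with finite extensions of $F$,
\[\Pic(C)\longrightarrow\Pic(C_{\overline{F}})^{G_F}\longrightarrow\Br(F)\longrightarrow\Br(F(C)).\]
So $\alpha$ is the image of an invariant divisor class $\ell$. After adding an $F$-rational divisor, we may assume that $\ell$ has degree $N\geq1$. The set $Z$ of points $z\in C(\overline{F})$ with $[N(z)]=\ell$ is a torsor under $E[N]$.

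Choose $Q\in E(F)$ of order $2N$, and let $S\subset E[N]$ be the subgroup generated by $2Q$. By the Weil pairing, $E[N]/S\cong\mu_N\cong\mathbb{Z}/N\mathbb{Z}$. So the torsor $Z/S$ has a point over a cyclic extension $F'/F$. This means that some orbit $z+S\subset Z$ is stable under $G_{F'}$.

The sum of the elements of $S$ is $N(N-1)Q$. It follows that the divisor
\[\sum_{e\in S}\big(z+e-(N-1)Q\big)\]
is linearly equivalent to $N(z)$. This divisor is defined over $F'$ and represents $\ell$. Hence $\alpha_{F'}=0$.
\end{proof}

\begin{lemma}\label{lem:T2}
If $E$ satisfies \ref{T2}, then every $E$-torsor has a closed point of degree at most $4$.
\end{lemma}

\begin{proof}
Represent the torsor by a cocycle $\xi:G_F\to E_{\mathrm{tors}}$. Since $g-1$ is surjective, we can subtract a coboundary so that $\xi(g)=0$. For every $h\in G_F$ we have $gh=hg$, and so
\[g\,\xi(h)=\xi(gh)=\xi(hg)=\xi(h).\]
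Thus $\xi$ takes values in $\ker(g-1)$, which is a $G_F$-stable subgroup of order at most $4$. The $E$-torsor therefore contains a torsor under this finite group.
\end{proof}

\begin{theorem}\label{thm:laurent}
A class $\alpha\in\Br(F)$ is split by a genus one curve if and only if $\alpha$ has a cyclic splitting field or has index $4$.
\end{theorem}

\begin{proof}
Suppose that $\alpha$ is split by a genus one curve. By Lemmas \ref{lem:dichotomy}, \ref{lem:T1} and \ref{lem:T2}, either $\alpha$ has a cyclic splitting field or its index is at most $4$. Classes of index at most $3$ are cyclic.

Conversely, a class of index at most $4$ is split by a genus one curve, by \cite{dJH}. Any other class with a cyclic splitting field is represented by a cyclic algebra of degree at least $3$, and Theorem \ref{thm:cyclic} applies.
\end{proof}

\subsection{Admissible indices}
To apply Theorem \ref{thm:laurent} we use two standard facts about $F$; see \cite[Chapter 7]{TW}. First, a tensor product of symbol algebras in disjoint pairs of the variables $t_i$ is a division algebra. Second, $\Br(F)\cong\HH^2(G_F,\mathbb{Q}/\mathbb{Z})$ is the group of continuous alternating forms on $G_F$. Extension of scalars corresponds to restriction of forms, and $(t_i,t_j)_p$ corresponds to the standard symplectic form modulo $p$ in the coordinates $i$ and $j$.

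\begin{corollary}\label{cor:counter}
Let $n=p_1\cdots p_s$ be a product of primes that are not all distinct, and assume $n\neq4$. Then the class
\[\alpha=(t_1,t_2)_{p_1}+\dots+(t_{2s-1},t_{2s})_{p_s}\in\Br\big(k(t_1,\dots,t_{2s})\big)\]
has index $n$, and is not split by any genus one curve.
\end{corollary}

\begin{proof}
The index divides $n$, so it suffices to prove both claims over $F$, with $m=2s$. There $\alpha$ has index $n$, by the first fact.

Let $p$ be a prime with $p^2\mid n$. The $p$-primary part of $\alpha$ is an alternating form of rank at least $4$ on $G_F/pG_F$. If $F'/F$ is cyclic, then the image of $G_{F'}$ in $G_F/pG_F$ has codimension at most $1$. Such a subspace is not totally isotropic, so $\alpha_{F'}\neq0$. (Compare the example of Wadsworth in \cite[Section 3]{MR}.) Now apply Theorem \ref{thm:laurent}.
\end{proof}

\begin{example}\label{exmp:twelve}
The smallest cases of Corollary \ref{cor:counter} have index $8$, $9$ and $12$. For the last of these, four variables are enough: the same argument applies to
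\[\alpha=(t_1,t_2)_6+(t_3,t_4)_2\in\Br\big(k(t_1,t_2,t_3,t_4)\big).\]
The primary components of $\alpha$ have index $4$ and $3$. So each of them is split by a genus one curve, while $\alpha$ is not.

The reason is that the two components need different Jacobians over $F$. The component of index $4$ has no cyclic splitting field, so it forces \ref{T2}. By Lemma \ref{lem:T2}, no torsor under such a curve can have index divisible by $12$.
\end{example}

\begin{theorem}\label{thm:indices}
Let $k$ be any field of characteristic zero.
\begin{enumerate}
\item If $n$ is not squarefree, then $n$ is admissible over $k$ if and only if $n=4$.
\item If $n$ divides $30$ and $\zeta_n+\zeta_n^{-1}\in k$, then $n$ is admissible over $k$.
\item Suppose that $n$ is squarefree and $\zeta_n+\zeta_n^{-1}\in k$. Suppose also that, for each prime $p\mid n$, all division algebras of degree $p$ over extensions of $k$ are cyclic. Then $n$ is admissible over $k$.
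\end{enumerate}
\end{theorem}

\begin{proof}
Every $n\leq5$ is admissible, by \cite{dJH}. Part (1) then follows from Corollary \ref{cor:counter}, applied over $\overline{k}$. Part (2) follows from Corollary \ref{cor:six}. In part (3), primary decomposition shows that every division algebra of degree $n$ over an extension of $k$ is cyclic. So Theorem \ref{thm:cyclic} applies when $n\geq3$.
\end{proof}

\begin{thebibliography}{BVdB26}

\bibitem[AA21]{AA} B.~Antieau and A.~Auel, \emph{Explicit descent on elliptic curves and splitting Brauer classes}, arXiv:2106.04291.

\bibitem[AAS26]{AAS} B.~Antieau, A.~Auel, and F.~Scavia, \emph{Splitting Brauer classes by genus one curves over number fields}, arXiv:2607.26915.

\bibitem[AG60]{AG} M.~Auslander and O.~Goldman, \emph{The Brauer group of a commutative ring}, Trans. Amer. Math. Soc. \textbf{97} (1960), 367--409.

\bibitem[BVdB26]{BVdB} P.~Belmans and M.~Van den Bergh, \emph{Division algebras of degree 5 are cyclic}, arXiv:2612.05994.

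\bibitem[C\u{a}l02]{Ca} A.~C\u{a}ld\u{a}raru, \emph{Derived categories of twisted sheaves on elliptic threefolds}, J. Reine Angew. Math. \textbf{544} (2002), 161--179.

\bibitem[CK12]{CK} M.~Ciperiani and D.~Krashen, \emph{Relative Brauer groups of genus 1 curves}, Israel J. Math. \textbf{192} (2012), 921--949.

\bibitem[dJH12]{dJH} A.~J.~de Jong and W.~Ho, \emph{Genus one curves and Brauer--Severi varieties}, Math. Res. Lett. \textbf{19} (2012), 1357--1359.

\bibitem[GS17]{GS} P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, second ed., Cambridge University Press, 2017.

\bibitem[KL08]{KL} D.~Krashen and M.~Lieblich, \emph{Index reduction for Brauer classes via stable sheaves}, Int. Math. Res. Not. IMRN (2008).

\bibitem[Kom04]{Ko} T.~Komatsu, \emph{Arithmetic of Rikuna's generic cyclic polynomial and generalization of Kummer theory}, Manuscripta Math. \textbf{114} (2004), 265--279.

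\bibitem[Lic69]{Li} S.~Lichtenbaum, \emph{Duality theorems for curves over $p$-adic fields}, Invent. Math. \textbf{7} (1969), 120--136.

\bibitem[MR24]{MR} E.~Mackall and N.~Rekuski, \emph{Elliptic curves and their principal homogeneous spaces: splitting Severi--Brauer varieties}, arXiv:2401.10493.

\bibitem[RS26]{RS} Z.~Reichstein and F.~Scavia, \emph{Brauer classes not split by genus one curves}, Invent. Math. (2026), arXiv:2508.07447.

\bibitem[RV99]{RV} F.~Rodriguez Villegas, \emph{Modular Mahler measures I}, Topics in number theory, Kluwer, 1999, pp.~17--48.

\bibitem[Sil94]{Si} J.~H.~Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Graduate Texts in Mathematics, vol.~151, Springer, 1994.

\bibitem[ST68]{ST} J.-P.~Serre and J.~Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. (2) \textbf{88} (1968), 492--517.

\bibitem[TW15]{TW} J.-P.~Tignol and A.~R.~Wadsworth, \emph{Value functions on simple algebras, and associated graded rings}, Springer, 2015.

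\end{thebibliography}
\end{document}
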